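# The Hilbert function and regularity of generic subspace arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hilbert function of a general union of linear subspaces of $\mathbb P^N$ in every degree $d\ge d_0(N)$. The number and dimensions of the subspaces are arbitrary, and the subspaces may intersect. This gives the entire Hilbert function and the exact regularity for all but finitely many lists of dimensions in each $\mathbb P^N$. In particular, the conjecture of Carlini, Catalisano and Geramita has at most finitely many exceptions in each $\mathbb P^N$.

## 1. Introduction

We work over an algebraically closed field $\Bbbk$ of characteristic $0$. Let $X\subset\mathbb P^N$ be a union of $n$ general linear subspaces of codimensions $c_1,\dots,c_n\in[2,N]$. (Hyperplane components would only shift degrees.) Define $a_m(d)$ by
$$\sum_{m\ge 0}a_m(d)z^m=\frac{\prod_{i=1}^n(1-z^{c_i})}{(1-z)^{d+1}}.$$

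**Previous results.**

- Derksen [D] proved that $\dim(I_X)_d=a_N(d)$ for $d\ge n$. Conca and Tsakiris [CT2] reproved and generalized the resulting formula for the Hilbert polynomial.
- Hartshorne and Hirschowitz [HH] found the Hilbert function of general lines.
- Carlini, Catalisano and Geramita treated degree $2$ [CGG2], and one plane together with lines [CGG1]. In [CGG1] they conjectured that general pairwise disjoint subspaces always impose conditions of maximal rank.
- The stationarity lemma of [BC] gives maximal rank for $k$-planes outside an interval of about $\binom{d+k}{k}$ values of $n$. Kupiec [K] studied codimension $2$.
- The bound $\operatorname{reg}I_X\le n$ of [DS] was improved to $n-\lfloor n/(2N-1)\rfloor$ in [CT1], and to about $(N-1)\sqrt{2n}$ by Hong, Huang and Tsakiris [HHT].

Both [CT1] and [HHT] describe the Hilbert function problem beyond lines as largely open. We prove the following.

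**Theorem 1.** *There is $d_0(N)$ such that the following holds for all $d\ge d_0(N)$, all $n$ and all $c_i$. If*
$$a_0(d),\dots,a_{N-1}(d)>0\quad\text{and}\quad a_N(d)\ge0,\tag{1.1}$$
*then $\dim(I_X)_d=a_N(d)$ and $H^i(\mathcal I_X(d))=0$ for $i>0$. Otherwise $(I_X)_d=0$.*

Thus $\dim(I_X)_d$ is the coefficient of $z^N$ in Fröberg's truncated series [F] for forms of degrees $c_i$ in $d+1$ variables.

**Theorem 2.** *There is $n_0(N)$ such that the following holds for $n\ge n_0(N)$. Let $\rho$ be the least integer with $a_N(d)\ge0$ for all integers $d\ge\rho$. Then*
$$\dim(I_X)_d=\begin{cases}0,&d<\rho,\\ a_N(d),&d\ge\rho,\end{cases}\qquad \operatorname{reg}I_X=\rho+1.$$

**Corollary 3.** *Suppose the subspaces are pairwise disjoint. Then $H^0(\mathcal O_{\mathbb P^N}(d))\to H^0(\mathcal O_X(d))$ has maximal rank whenever $d\ge d_0(N)$ or $n\ge n_0(N)$.*

**Corollary 4.** *If all $c_i=c$, then $\operatorname{reg}I_X=\xi n^{1/c}+O_N(1)$, where $\xi$ is the largest real zero of*
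$$\sum_{0\le i\le N/c}\frac{(-1)^i x^{N-ci}}{i!\,(N-ci)!}.$$
*For $c=2$, $\xi$ is twice the largest zero of the Hermite polynomial $H_N$.*

We do not make $d_0$ and $n_0$ explicit, and we make no claim about the finitely many remaining cases.

**Plan.** The main task is to prove $H^0=0$ when the Euler characteristic first becomes nonpositive. We degenerate $\mathbb P^N$ to towers of $\mathbb P^1$-bundles, and then to products of lines. We slice these products until the subspaces become general points. At each step the Euler characteristic must be divided *exactly* among the pieces. Sections 4 and 5 provide two ways of doing this.

The framework is the Horace method of [HH], with a degeneration of the ambient space as in [CM]. Accumulating free points is an idea from [AH]. The polynomials $Z_W$ below are those of Shearer [Sh] and Scott–Sokal [SS]. Splitting one factor according to the types of constraints is borrowed from He, Li, Sun and Zhang [HLSZ].

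## 2. Systems and their Euler characteristics

### Systems

For $j+a=N$, let $Y_{j,a}$ be the fibre product over $\mathbb P^a$ of $j$ copies of $\mathbb P(\mathcal O\oplus\mathcal O(1))$. Thus $Y_{0,N}=\mathbb P^N$ and $Y_{N,0}=(\mathbb P^1)^N$.

Let $H$ be the hyperplane class of $\mathbb P^a$. For $i\le j$, let $E_i$ be the negative section of the $i$-th factor and put $D_i=E_i+H$. We regard sections of $\mathcal O(H)$ as sections of $\mathcal O(D_i)$ by multiplying by the equation of $E_i$. A general member of $|D_i|$ misses $E_i$, is isomorphic to $Y_{j-1,a}$, and has normal class $H$. For $j<i\le N$ put $D_i=H$.

General members of the $|D_i|$, together with the $E_i$, have simple normal crossings. Their intersections, called *strata*, are irreducible.

A *monomial ideal* is a nonzero ideal sheaf generated by monomials in the equations of such divisors, with exponents at most $M$. Here $M$ is a constant fixed in Lemma 8, depending only on the $N$ of Theorem 1. Since strata are irreducible, being monomial can be checked locally. To *delete* a divisor from a monomial ideal is to set its variable equal to $1$. Monomial ideals in disjoint sets of divisors are Tor-independent.

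A *flat of type* $S$, for $\emptyset\ne S\subset[N]$, is an intersection of general members of $|D_i|$ for $i\in S$. Two sets of equal size with the same intersection with $[j]$ define the same type.

A *system* $\mathcal P$ on $Y_{j,a}$ consists of:

- degrees $s_1,\dots,s_N$, with $s_i=d$ for $i>j$, defining $\mathcal L=\sum_{i\le j}(s_i-1)D_i+dH$;
- a union $X$ of flats, with $n_S$ flats of type $S$;
- a monomial ideal $F$ in further general divisors, called the *perturbation*.

We write $H^i(\mathcal P)$ and $\chi(\mathcal P)$ for the cohomology and Euler characteristic of $F\mathcal I_X\otimes\mathcal L$. Put
$$\operatorname{vol}(S)=\frac{\prod_{i\in S}s_i}{|S\setminus[j]|!},\qquad \operatorname{vol}=\operatorname{vol}([N]).$$
The *densities* of $\mathcal P$ are the numbers $n_S/\operatorname{vol}(S)$. A density vector $\nu=(\nu_S)$ is always nonnegative and constant on sets of the same type. We write $\mathbf 1_S$ for the indicator of the type $S$.

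The system is *$\delta$-tame* if:

- all $s_i\ge\delta^{-3}$;
- when $a\ge1$, we have $s_i\le\delta d$ for $i\le j$;
- besides the $E_i$, the ideal $F$ involves at most $\delta s_i$ divisors of class $D_i$.

It is *$\delta$-close to $\nu$* if it is $\delta$-tame and its densities are within $\delta$ of $\nu$. Implied constants never depend on $\delta$ or on the degrees.

### The polynomials $Z_W$

For $W\subset[N]$ put
$$Z_W(\nu)=\sum(-1)^r\nu_{S_1}\cdots\nu_{S_r},$$
summed over unordered families of disjoint nonempty subsets of $W$. Write $Z=Z_{[N]}$. For $v\in W$,
$$Z_W=Z_{W\setminus v}-\sum_{v\in S\subset W}\nu_SZ_{W\setminus S},\qquad \frac{\partial Z_W}{\partial\nu_S}=-Z_{W\setminus S}\quad(S\subset W).\tag{2.1}$$
Let $\Omega$ be the set of $\nu$ for which all $Z_W>0$. For $2\le c\le N$, call $\nu$ *$c$-critical* if all $Z_W\ge0$, $Z=0$, and $\nu_S>0$ whenever $|S|=c$.

**Lemma 5.**

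1. *If all $Z_W(\nu)\ge0$, then $Z_W$ is nonincreasing on the box $[0,\nu]$, and $Z_W(\nu)$ is nonincreasing in $W$.*
2. *If $\nu$ is $c$-critical, then $Z_W(\nu)>0$ for $W\ne[N]$.*
3. *Let $a=0$, $\nu\in\Omega$ and $\mu=Z(\nu)/Z_{S^c}(\nu)$. Then $\nu+\lambda\mathbf 1_S\in\Omega$ for $0\le\lambda<\mu$. At $\lambda=\mu$, all $Z_W\ge0$ and $Z=0$.*

*Proof.* Part 1 follows from (2.1) by induction on $|W|$.

For part 2, suppose $W\ne[N]$ is minimal with $Z_W=0$. Choose a $c$-set $S$ that meets $W$ and contains some $v\notin W$. Then
$$Z_{W\cup S}\le Z_{(W\cup S)\setminus v}-\nu_SZ_{W\setminus S}<0,$$
a contradiction.

For part 3, part 1 shows that $Z$ vanishes where the ray first leaves $\Omega$. ∎

Two reductions will be used on $(\mathbb P^1)^N$.

First, flats of type $\{i\}$ can be removed by lowering $s_i$. This divides $\nu_S$ by $\prod_{i\in S}(1-\nu_{\{i\}})$ and $Z_W$ by $\prod_{i\in W}(1-\nu_{\{i\}})$. So it preserves membership in $\Omega$ and $c$-criticality.

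Second, we may specialize flats as long as they stay pairwise disjoint and transversal to all other divisors. The sheaf then varies in a flat family, so semicontinuity applies. In particular, flats of one type with density at most $\eta<1$ can be moved to distinct nodes of a *grid* having $\lceil\eta^{1/N}s_i\rceil$ divisors in each relevant class. They then become part of the perturbation.

### Estimates

For a monomial ideal $F$, let $\varphi(b)$ be $1$ if the monomial with exponent vector $b$ lies in $F$, and $0$ otherwise. Its multigraded Hilbert series gives, in $K$-theory,
$$[F]=\sum_A\ \sum_{b\in[0,M-1]^A}c_{A,b}\Big[\mathcal O_{\Lambda_A}\Big(-\sum_{f\in A}b_ff\Big)\Big].\tag{2.2}$$
Here $A$ runs over sets of divisors, $\Lambda_A$ is their intersection, and
$$c_{A,b}=\sum_{A'\subset A}(-1)^{|A\setminus A'|}\varphi(b\text{ on }A',\ M\text{ elsewhere}).$$
The coefficient $c_{A,b}$ is linear in $\varphi$ and depends only on $F$ near the generic point of $\Lambda_A$.

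**Lemma 6.** *Let $\mathcal P$ be $\delta$-tame, with bounded densities $\nu$.*

1. *We have $\chi(\mathcal P)=(Z(\nu)+O(\delta))\operatorname{vol}$. Adding a flat of type $S$ lowers $\chi$ by $(Z_{S^c}(\nu)+O(\delta))\operatorname{vol}(S^c)$.*
2. *Replace $F$ by a formal integer combination of monomial ideals in the same divisors, with combined indicator $\varphi=O(1)$. Suppose this combination vanishes away from a union of strata $\Lambda$ of type $S$. Then its Euler characteristic is*
$$\sum_\Lambda\big(c_\Lambda Z_{S^c}(\nu)+O(\delta)\big)\operatorname{vol}(S^c),$$
*where $c_\Lambda$ is its generic length along $\Lambda$. There is no error term if $S=[N]$. The same holds for vectors of such combinations, with the $\ell^1$ norm.*

*Proof.* Consider a stratum cut out by divisors $f$. Let $s_f$ be the degree attached to the class of $f$, counting $E_i$ with $D_i$. On this stratum, any bounded twist of $\mathcal L$ has Euler characteristic $O(\operatorname{vol}/\prod s_f)$. On a flat of type $S$ the value is $(1+O(\delta))\operatorname{vol}(S^c)$. If a class $D_i$ with $i\le j$ is repeated, the bound gains a factor $\delta$, because $D_i^2=D_iH$.

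Now expand $[\mathcal I_X]=\prod_L(1-[\mathcal O_L])$. Collections of flats with no such repetition give the terms of $Z$, or of $Z_{S^c}$ after restriction to a flat. The factorials in $\operatorname{vol}$ account for the choices of disjoint subsets of the last $a$ indices. All other collections have total relative size $O(\delta)$.

In (2.2), each additional divisor of class $D_i$ costs a factor $1/s_i$, and there are $O(\delta s_i)$ of them. In part 2, $c_{A,b}=0$ unless $A$ contains the divisors defining some $\Lambda$. Both assertions follow. ∎

## 3. Cuts and vanishing in $\Omega$

Take $v=j+1$ if $a\ge1$, and any $v$ if $a=0$. Let $B=\{y=0\}$ be a general member of $|D_v|$, and fix a *thickness* $T<s_v$.

Blow up $B\times0$ in $Y\times\mathbb A^1_t$. The special fibre is $Y\cup P$, where $P=Y_{j+1,a-1}$ if $a\ge1$, and $P\cong Y$ if $a=0$. Let $e$ and $y'$ be the equations of $P$ and $Y$, and write
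$$t=ey',\qquad y=ew.$$
On $P$, the divisor $y'=0$ is $E_v$. The divisor $w=0$ has class $D_v$ and is general up to an automorphism.

Each divisor of the system may be kept fixed, and is then called *vertical*. A divisor of class $D_v$ may instead be made *horizontal*, by moving it as $y=t\ell$ with $\ell$ a general section of $\mathcal O(H)$. Its limit $w=y'\ell$ is a general member of $|D_v|$ on $P$ and misses $Y$. A flat is made horizontal by making exactly one of its divisors horizontal.

Use the line bundle $\mathcal L(-(T-1)P)$. Restriction to $P$ presents the limit sheaf as an extension of two systems:

- The *slab* $\mathcal S$ on $P$ has $s_v=T$, and $H$-degree $d-T+1$ if $a\ge2$. It carries the traces of all the flats and of the perturbation.
- The *remainder* $\mathcal R$ on $Y$ has line bundle $\mathcal L(-TD_v)$. The horizontal flats are omitted, and the horizontal divisors of $F$ are deleted.

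We call this a *plain cut*. By flatness and semicontinuity,
$$\chi(\mathcal P)=\chi(\mathcal S)+\chi(\mathcal R),\qquad H^i(\mathcal S)=H^i(\mathcal R)=0\ \Longrightarrow\ H^i(\mathcal P)=0.\tag{3.1}$$

**Proposition 7.** *For each compact set $\mathcal C\subset\Omega$ there are $\delta>0$ and a function $d_*(s_1,\dots,s_j)$ with the following property. If $\mathcal P$ is $\delta$-close to a point of $\mathcal C$, and $d\ge d_*$ when $a\ge1$, then $H^i(\mathcal P)=0$ for $i>0$.*

*Proof.* By compactness it suffices to treat one $\nu$. The Taylor resolution of $F$ changes the degrees by relative amounts $O(\delta)$, so we may assume $F=\mathcal O$.

*The case $a=0$.* Induct on $N$, after removing types of size one. By (2.1) there are numbers $\theta_S>\nu_SZ_{S^c}/Z_{[N-1]}$, for $S\ni N$ with $|S|\ge2$, whose sum is $1$.

Choose $s_N$ fibres of the last projection. Assign about $\theta_Ss_N$ of them to the type $S$, and distribute the flats of type $S$ evenly among these. The trace on such a fibre has densities near $\nu|_{[N-1]}+(\nu_S/\theta_S)\mathbf 1_{S\setminus N}$. This vector lies in $\Omega$ by Lemma 5.

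Restrict to the $s_N$ fibres in succession. Each trace has no higher cohomology, by induction. The last residual has degree $-1$ on the last factor and is acyclic.

*The case $a\ge1$.* Induct on $a$. Choose $\theta>0$ with $\nu/(1-\theta)\in\Omega$. Make plain cuts of a large fixed thickness. When the remainder has degree $x$, keep
$$\Big\lfloor n_S\Big(\frac{(x-\theta d)_+}{d-\theta d}\Big)^{|S\setminus[j]|}\Big\rfloor$$
flats of each type $S\not\subset[j]$. Every slab is close to a point of the compact box $[0,\nu/(1-\theta)]\subset\Omega$, so it has no higher cohomology.

We reach a remainder of degree about $\theta d$ whose flats all have types contained in $[j]$. Let $\pi$ be the projection to $\mathbb P^a$. For given $s_1,\dots,s_j$ there are finitely many choices for the numbers of flats. So by Serre vanishing it suffices to prove $R^i\pi_*(\mathcal I_X\otimes\mathcal L)=0$ for $i>0$.

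Resolve each ideal of a flat by its Koszul complex, and tensor these complexes with $\mathcal L$. Consider all tuples of flats in a fibre $(\mathbb P^1)^j$. Call a tuple *bad* if this tensor product has nonzero hypercohomology in positive degree. Badness is a closed condition.

Suppose a component of the bad locus had codimension at most $a$. At its general point, all but at most $a$ of the flats would be jointly general. The complexes of the exceptional flats consist of bounded twists in nonpositive cohomological degrees. The case $a=0$ would then show that the tuple is not bad.

So the bad locus has codimension greater than $a$. For general $X$, no fibre over $\mathbb P^a$ is bad. Base change finishes the proof. ∎

This already settles critical systems with $c=N$, as follows. Suppose $\nu$ is $N$-critical, $\mathcal P$ is sufficiently close to $\nu$, $d$ is large if $a\ge1$, and $\chi(\mathcal P)\le0$. Removing the points gives densities in $\Omega$, where $h^0=\chi$. General points impose conditions of maximal rank, so
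$$H^0(\mathcal P)=0.\tag{3.2}$$

## 4. Exact cuts

Fix $2\le c<N$ and put $k=N-c$. List $[N]\setminus v$ in order of decreasing degree as $b_0,\dots,b_k$, followed by a set $U$ of $c-2$ indices. If $a\ge2$, then $b_0$ has class $H$. Put
$$S_q=\{v\}\cup U\cup\{b_q\}.$$

Choose general $u_r\in H^0(D_r)$ for $r\in U$. A *node flat of colour $q$* is a flat of type $S_q$ moving as
$$y=t^{1-\beta_i}\ell_i,\qquad u_r=t^{\gamma_{ir}}z_{ir}\ \ (r\in U),\qquad g_i=0.\tag{4.1}$$
Here $\ell_i,z_{ir}\in H^0(H)$ and $g_i\in H^0(D_{b_q})$ are general. The *weight* $\beta_i\in(0,1)$ and the numbers $\gamma_{ir}>N$ are rational, and we extract a root of $t$ as needed. For general $t$ these flats are jointly general. Write $\beta_A=\sum_{i\in A}\beta_i$.

Call a nonzero affine form in the parameters $(\beta,\gamma)$ *small* if its coefficients are integers of absolute value at most $M$. The parameters are *generic* if no small form vanishes on them.

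**Lemma 8.** *For suitable $M$ and generic parameters, (3.1) holds for a cut with node flats. The node flats contribute a monomial factor $G$ to the perturbation of the slab, and a monomial factor $R$ to that of the remainder. The ideal $R$ is trivial away from $y=u=0$.*

*Near a point where $g_i$ vanishes exactly for $i\in A$, the following hold.*

1. *$R$ depends only on the signs of the small forms in the parameters of the flats in $A$.*
2. *If the $\ell_i$ and $z_{ir}$ with $i\in A$ do not vanish at the point, then*
$$R=\sum_{A'\subset A}\Big(\prod_{i\in A\setminus A'}g_i\Big)\big(u,\,y^{\lfloor\beta_{A'}\rfloor}\big),\qquad G=\sum_{A'\subset A}\Big(\prod_{i\in A\setminus A'}g_i\Big)\big(u,\,y'^{\,|A'|-\lfloor\beta_{A'}\rfloor}\big).$$

*Proof.* First treat $e,y',w,u_r,\ell_i,z_{ir},g_i$ as independent variables. Let $W_t$ be the union of the varieties (4.1) inside $ey'=t$, with $y=ew$. Then $W_t$ is a torus translate of $W_1$, with weights $1,\ \beta_i-1,\ -\gamma_{ir}$ on $y',\ell_i,z_{ir}$. Its limit is therefore defined by an initial ideal $\mathfrak J$ containing $ey'$.

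At most $N$ of the $g_i$ vanish at a point of $Y\cup P$. So locally only finitely many ideals of $W_1$ occur. Each is homogeneous for the following gradings: scaling $w$ with all the $\ell_i$; scaling $u_r$ with all the $z_{ir}$; scaling one $g_i$; and scaling $(e^{-1},w,y')$. Modulo these gradings, the weights of $y',\ell_i,z_{ir}$ are independent coordinates.

Apply finiteness of the Gröbner fan [St, Ch. 1–2] to the homogenizations of these ideals. It shows that $\mathfrak J$ depends only on the signs of finitely many integer affine forms. When none of them vanishes, $\mathfrak J$ is one of finitely many monomial ideals. Choose $M$ to bound all the coefficients and exponents that occur.

Now pull back to the blow-up. The variables vanishing at a point of the limit, together with the equations of the other divisors through it, are part of a regular system of parameters. Free resolutions of monomial ideals therefore stay exact, and the pulled-back family is flat by the local criterion. Restriction to $P$ gives (3.1), with $G=\mathfrak J\mathcal O_P$ and $R=(\mathfrak J:e)\mathcal O_Y$. The support statement is clear from (4.1). This proves everything except part 2.

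For part 2, grade by monomials in the $g_i$. Fix a monomial and let $A'$ be the set of $i$ for which $g_i$ does not divide it. Over $\Bbbk(\ell,z)$, with $w=1$, the corresponding graded piece is the ideal of $m=|A'|$ points.

Suppose $m\ge1$. Since $\gamma_{ir}>N$, Lagrange interpolation shows that each $u_r$ lies in the limit. Put $b=\lfloor\beta_{A'}\rfloor$ and $\Pi=\prod_{i\in A'}(y-t^{1-\beta_i}\ell_i)$. Expanding with $y^{-1}=y'/t$ gives
$$y^{b+1-m}\,\Pi\longrightarrow y^{b+1},\qquad t^{\beta_{A'}-b}\,y^{b-m}\,\Pi\longrightarrow\pm\Big(\prod\ell_i\Big)y'^{\,m-b}.$$
The ideal $(u,yy',y^{b+1},y'^{\,m-b})$ has colength $m$, so it is the limit. ∎

When $a=1$, the $H$-divisors are pairwise disjoint. Deleting an $H$-divisor $f$ from $F$ then raises $\chi$ by a number $\lambda_f$. This number is independent of $d$, of the other $H$-divisors, and of the flats involving $H$. Call $(f,f')$ a *unit pair* if $\lambda_f-\lambda_{f'}=1$. The system *has a stock* if it has at least $\sqrt d$ disjoint unit pairs.

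**Lemma 9 (exact cut).** *Let $\nu$ satisfy $Z_W(\nu)>0$ for all $W\subset[N]\setminus v$. There is a constant $C$ such that the following holds for small $\delta$. Suppose a plain cut has $\delta$-tame slab $\mathcal S$ and remainder $\mathcal R$, and that:*

- *the densities of $\mathcal S$ are bounded, and those of types not containing $v$ are within $\delta$ of $\nu$;*
- *for every $c$-set $S\ni v$, both $\mathcal S$ and $\mathcal R$ have at least $C\delta\operatorname{vol}_{\mathcal S}(S)$ flats of type $S$.*

*Let $\chi_*$ be an integer with $|\chi(\mathcal S)-\chi_*|\le\delta\operatorname{vol}_{\mathcal S}$. Then there is a cut $(\mathcal S',\mathcal R')$ satisfying (3.1) with $\chi(\mathcal S')=\chi_*$.*

*The slab $\mathcal S'$ is $O(\delta)$-close to the densities of $\mathcal S$. The remainder $\mathcal R'$ differs from $\mathcal R$ by $O(\delta)\operatorname{vol}_{\mathcal S}(S_0)$ flats of type $S_0$, and by a factor $R$ in the perturbation. The ideal $R$ is trivial away from $B$ and involves $O(s_i^{2/3})$ divisors of class $D_i$. Moreover:*

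*(a) If $a\ge2$, deleting suitable $H$-divisors turns $R$ into the ideal of a general point.*

*(b) If $a=2$, then $\mathcal S'$ has a stock.*

*(c) Suppose $a=1$, and that $F$ has $Q$ disjoint vertical unit pairs with $C\prod_{i<N}s_i\le Q\le\delta T$. Then we may take $R$ to be the ideal of a general point, at the cost of making one member of each pair horizontal.*

*Proof.* We take the node flats from among the horizontal flats of the plain cut.

*Boards.* For $1\le q\le k$ put $m_q=\lceil s_{b_q}^{2/3}\rceil$. Board $q$ has $m_q$ *blocks*, each consisting of one node flat of each colour $0,\dots,q-1$. It also has $m_q$ *tracers*, which are node flats of colour $q$.

Choose base values for the parameters as follows. On each board, all tracers have the same weight, and each block together with a tracer has total weight $1$. Every board flat of nonzero colour has weight less than $1/(4N^2)$. There are no other rational affine relations among the parameters, including those of the special flats introduced below. A form vanishing at the base values then has constant coefficients on each block.

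Lower the weight of the colour-$0$ flat of block $i$ by $\theta_i$, and raise the weight of tracer $l$ by $\xi_l$. Take all the $\theta$'s and $\xi$'s to be distinct powers of a sufficiently small number, using separate ranges of exponents for different boards. The parameters are now generic, and we replace them by nearby rationals giving the same signs.

On each board, begin with every $\theta$ larger than every $\xi$. Reverse this order by $m_q^2$ *switches*, each exchanging an adjacent pair of magnitudes $\theta_i>\xi_l$. A switch changes the sign of a small form only if that form involves tracer $l$ and the whole of block $i$.

By Lemma 8, a switch therefore changes $R$ only along one stratum, of type $\{v\}\cup U\cup\{b_0,\dots,b_q\}$. The total weight of the block and tracer crosses $1$, so the generic colength of $R$ along this stratum increases by one. Put
$$\omega_q=Z_{W_q}(\nu)\operatorname{vol}_{\mathcal S}(W_q),\qquad W_q=\{b_{q+1},\dots,b_k\}.$$
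By Lemma 6 and (3.1), a switch on board $q$ raises the Euler characteristic of the slab by $(1+O(\delta))\omega_q$. For $q=k$ it raises it by exactly $1$.

*Special flats.* If $a\ge2$, add one special block with colours $1,\dots,k$ and weights in $(1/(2N),1/N)$. Let $\beta_*$ be its total weight. Add also $2\lceil\sqrt d\rceil$ special flats of colour $0$. Half of them are *heavy*, with weights slightly greater than $1-\beta_*$. The others are *light*, with weights slightly smaller.

*Adjustment.* By the ordering of the degrees, the node flats use $O(s_i^{2/3})=O(\delta s_i)$ divisors of each class. So introducing them changes $\chi(\mathcal S)$ by $O(\delta)\operatorname{vol}_{\mathcal S}$.

Making one more flat of type $S_0$ horizontal lowers the Euler characteristic of the slab by $(1+O(\delta))\omega_0$. Indeed, its former vertical trace is either empty or contributes $O(T/d)\omega_0$. After moving $O(\delta)\operatorname{vol}_{\mathcal S}(S_0)$ such flats in one direction or the other, the deficit $\chi_*-\chi(\text{slab})$ lies in $[0,2\omega_0)$.

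Since $\omega_{q-1}/\omega_q=O(s_{b_q})=o(m_q^2)$, board $q$ has enough switches to bring a deficit in $[0,2\omega_{q-1})$ into $[0,2\omega_q)$. The last board brings it to $0$.

*Proof of (a).* Fix one heavy flat. Keep $y$, the $u_r$, and the $g_i$ of this flat and of the special block. Delete all other $H$-divisors of $R$. The surviving board flats have weight less than $1/(4N^2)$. So a set of at most $N$ surviving flats has weight at least $1$ only if it contains the heavy flat and the whole special block. These already cut out a point. By Lemma 8(2), what remains of $R$ is the ideal of that point.

*Proof of (b).* The divisors $g_i$ of the special colour-$0$ flats are fibres of the slab over $\mathbb P^1$. Lemma 8(2) describes $G$ along them. By the same weight calculation, the ideals along a heavy fibre and a light fibre differ by exactly one point. These fibres therefore form unit pairs.

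*Proof of (c).* Use just $k+1$ node flats, one of each colour. Give them total weight slightly greater than $1$, with every proper partial sum less than $1$. By Lemma 8(2), $R$ is the ideal of a point. Adjust the flats of type $S_0$ as before. The choices within the $Q\ge2\omega_0$ unit pairs give $Q+1$ consecutive values of the Euler characteristic, which suffices to reach $\chi_*$. ∎

## 5. Products of lines

Call the degrees *$K$-separated* if, after reordering, $s_i\ge s_{i+1}^{10}/K$ for all $i<N$, and $s_1\le s_N^K$.

**Proposition 10.** *Let $\nu$ be $c$-critical and let $K\ge1$. For sufficiently small $\delta$, every system on $(\mathbb P^1)^N$ that is $\delta$-close to $\nu$, has $K$-separated degrees, and has $\chi\le0$, satisfies $H^0=0$.*

*Proof.* Induct on $N$. The case $N=c$ is (3.2), so let $k=N-c\ge1$. Remove the types of size one, enlarging $K$ if necessary. Write the space as $B\times\mathbb P^1$, with coordinate $y$ on the last factor. Here $o(1)$ refers to $\delta\to0$.

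Remove flats of a $c$-type not containing $N$ for as long as $\chi$ stays nonpositive. This changes the densities by $O(\delta)$. Afterwards
$$|\chi|=O(\operatorname{vol}/s_{N-1}^2)=o(\operatorname{vol}_B).$$

### Step 1. Reduction to one main type

For $S\ni N$ put $\mu_S=Z_{[N-1]}/Z_{S^c}$ and $\theta_S=\nu_S/\mu_S$. By (2.1), $\sum\theta_S=1$. Let $\eta=\sqrt\delta$.

Cut the last factor into pieces of thickness about $\theta_Ss_N$, one for each $S$ with $\theta_S>0$. Give the piece for $S$ a fraction $\eta\theta_S$ of the flats of every type containing $N$. Give it also a fraction $1-\eta$ of the flats of type $S$.

By (2.1), each piece has $Z=O(\delta)$. Lemma 9 therefore lets us give every piece except the last Euler characteristic $0$. By (3.1) it suffices to treat one piece.

Let $T$ be its last degree. We factor out any equation of a $y$-divisor that divides $F$, which lowers $T$ by $O(\delta T)$. The piece has a *main type* $S\ni N$, of density $\mu_S+o(1)$. All other types containing $N$ have density $O(\eta)$. Those of size $c$ have density at least a constant times $\eta$. Let $X_0\subset B$ be the union of the flats whose types do not contain $N$.

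Choose $i_0\in S\setminus N$ and a $c$-set $V\supset\{i_0,N\}$. Put $S'=S\setminus N$ and $V'=V\setminus N$. We shall set aside some flats for the constructions below. All remaining non-main flats involving $y$ go onto grids and become part of $F$. Fix the grids now, large enough to hold all of them. The perturbation is then $o(1)$-tame.

### Step 2. Degeneration into layers

Divide the *layers* $1,\dots,T$ into two halves, $[1,T_1]$ and $(T_1,T]$, where $T_1=\lfloor T/2\rfloor$. For a parameter $\tau$, attach to layer $t$ the point $y=\tau p_t$ in the first half, and $y=p_t$ in the second half. Other $y$-values are of the *first kind*, $\tau\alpha$, or of the *second kind*, $\alpha$. All the constants $p_t$ and $\alpha$ are distinct and nonzero. Give the $y$-divisors of $F$ values of the first kind.

A *carrier* is a flat $L\subset B$ of type $S'$ or $V'$, together with a *pattern* $P\subset[T]$. It represents the flats lying over $L$ at the layer points in $P$. Different carriers will have different $i_0$-coordinates, so they are disjoint.

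Near a point of $B$, use the divisors through that point as coordinates. Say that a monomial $m$ *lies on* a stratum through the point if none of the stratum's equations divides $m$. The ideal of the system decomposes as $\bigoplus_m m\cdot(\Pi_m(y))$.

If $\Pi_m\ne0$, its roots are the layer points of the carrier on which $m$ lies (if any), together with $h_1(m)$ roots of the first kind and $h_2(m)$ of the second. We shall always have $\deg\Pi_m\le T$. So the system has no higher direct image on $B$, and its direct image is locally
$$\bigoplus_m m\cdot\{f:\ \deg f<T,\ \Pi_m\mid f\}.$$

Write
$$f=f_1(y/\tau)+\tau^{1/2}(y/\tau)^{T_1}f_2(y),\qquad \deg f_1<T_1,\quad \deg f_2<T-T_1,$$
and let $\tau\to0$ in the coordinates $(f_1,f_2)$. Factor $\Pi_m=\Pi_1(y/\tau)\Pi_2(y)$, with factors of degrees $n_1,n_2$. For $0\le l<T-n_1-n_2$, the vector $(y/\tau)^l\Pi_m$ tends, after rescaling, to
$$(y^l\Pi_1,\,0)\ \text{ if } l+n_1<T_1,\qquad (0,\,y^{l+n_1-T_1}\Pi_2)\ \text{ otherwise}.$$
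These limits are independent, so they describe a flat limit of the direct image. Roots exceeding the capacity of one half become additional roots in the other half.

Filter the limit by evaluating $f_1$ and $f_2$ at the $p_t$, in decreasing order of $t$. The graded pieces have the form $J_t\mathcal I_{X_0}\otimes\mathcal L_B$, with $J_t$ a monomial ideal. A monomial with $\Pi_m\ne0$ belongs to the $t$-th piece exactly when $t$ is unoccupied under the following rule.

> First occupy the layers of the pattern. For $i=1,2$, the $h_i(m)$ further roots occupy the earliest free layers of half $i$. Any excess occupies the earliest free layers of the other half.

Put $\chi_t=\chi(J_t\mathcal I_{X_0}\otimes\mathcal L_B)$, so that $\sum_t\chi_t=\chi$. Since carriers are disjoint, their effects on the vector $(\chi_t)$ add. We shall arrange
$$\chi_1=\dots=\chi_{T-1}=0,\qquad\chi_T=\chi.\tag{5.1}$$

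### Step 3. Markers

Let $r_1,\dots,r_k$ be the indices outside $V$. Let $u=0$ be an intersection of general divisors in the $c-2$ classes $V'\setminus i_0$.

For each $l$, choose nested sets of general values
$$\Gamma_{l,0}\subset\dots\subset\Gamma_{l,e_l}$$
of the coordinate $x_{r_l}$. Here $|\Gamma_{l,e}|=T^e$, and $e_l$ is maximal with $T^{e_l}\le s_{r_l}/T$. Separation gives $e_l=O(1)$. Fix a constant integer $Q>1+\max e_l$, and define on $u=0$
$$g(x)=\sum_{l=1}^kQ^{k-l}\,\#\{e:\ x_{r_l}\in\Gamma_{l,e}\}.$$
For each *level* $(l,e)$, the set
$$\Sigma_{l,e}=\{u=0,\ \ x_{r_i}\in\Gamma_{i,0}\ (i<l),\ \ x_{r_l}\in\Gamma_{l,e}\}$$
is a superlevel set $\{g\ge g_{l,e}\}$. Equality holds generically on all but a fraction at most $1/T$ of its components, and on all of them if $e=0$.

Choose an integer $\Delta=o(T)$ exceeding the number of roots that $F$ contributes to any nonzero $\Pi_m$. For $x\in\Gamma_{l,e_l}$, place
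$$\Delta\,Q^{k-l}\,\#\{e:x\in\Gamma_{l,e}\}$$
flats over $\{u=0,\ x_{r_l}=x\}$, at distinct $y$-values of the first kind. These *markers* have codimension $c$. There are $O(\Delta s_{r_l}/T)$ of each type, so enough flats are available.

Repeat the construction with new sets $\Gamma$, using values of the second kind. Then $h_1$ and $h_2$ are bounded by some $\bar h=o(T)$. By the choice of $\Delta$,
$$h_1(m)\ge\Delta g_{l,e}\iff m\text{ lies on a component of }\Sigma_{l,e}.\tag{5.2}$$
The analogous statement holds for $h_2$.

### Step 4. Transfers

A *transfer of size $\omega$* between layers $t$ and $t'$ changes the vector $(\chi_t)$ by $\omega(\mathbf e_t-\mathbf e_{t'})$, up to an error of $\ell^1$ norm $o(\omega)$.

Take a general carrier of type $V'$ with a one-element pattern. By Lemma 6, changing that element gives a transfer between any two layers, of size
$$\omega_0=Z_{V^c}(\nu)\operatorname{vol}(V^c).$$

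For finer transfers, fix a level $(l,e)$. Put $J=\Delta g_{l,e}$ and $t_0=\lfloor T/4\rfloor$. For $t_0<t\le0.8T$, put
$$P=[1,t-1]\setminus(t_0-J,t_0].$$
Take two carriers of type $V'$ inside $u=0$. Compare the two assignments of patterns
$$(P\cup\{t_0\},\ \emptyset)\qquad\text{and}\qquad(P,\ \{t_0\}).$$
They use the same number of flats.

Adding $t_0$ to the empty pattern always occupies exactly the extra layer $t_0$. Adding $t_0$ to $P$ also occupies exactly one extra layer. That layer is $t_0$ if $h_1(m)<J$. It is $t$ if $h_1(m)=J$ and $h_2(m)=0$.

By (5.2), the difference between the two effects is supported on $L\cap\Sigma_{l,e}$. Lemma 6 shows that exchanging the two assignments is a transfer between $t_0$ and $t$, of size
$$\omega_{l,e}=T^eZ_W(\nu)\operatorname{vol}(W),\qquad W=\{r_{l+1},\dots,r_k\}.$$
At level $(k,0)$ the transfer has size $1$ and no error.

Interchange the two halves and use the second set of markers. This gives transfers between $T_1+t_0$ and the layers that follow it cyclically, up to about $0.3T$. Consequently, at each level, any two layers can be joined by at most three transfers. In the sequence
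$$\omega_0,\ \omega_{1,e_1},\dots,\omega_{1,0},\ \omega_{2,e_2},\dots,\omega_{k,0}=1,$$
each term is $O(T^2)$ times the next.

Now install the following *auxiliary* carriers:

- for each layer $t$, $\lceil T^2\operatorname{vol}(V')/s_{i_0}\rceil$ general carriers of type $V'$ with pattern $\{t\}$;
- $T^4$ copies of each two-carrier device above, in each of its two states.

We have $s_{i_0}\ge T^{10}/K$. So these carriers use $O(T^{-4})\operatorname{vol}(V')$ flats, which are available. Their total number is $o(\operatorname{vol}(V'))$, and the two-carrier devices account for $O(T^5)=o(s_{i_0})$ of them.

### Step 5. Placing the main flats

Put $\omega_S=Z_{S^c}(\nu)\operatorname{vol}(S^c)$. By Lemma 6 there is $\varepsilon=o(1)$ with two properties. Before the main flats are placed,
$$\chi_t=(Z_{[N-1]}(\nu)+O(\varepsilon))\operatorname{vol}_B.$$
A general carrier of type $S'$ with pattern $P$ lowers $\chi_t$ by $(1_{t\in P}+O(\varepsilon))\omega_S$.

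In each half, number the layers from the start of that half, and proceed as follows. Take $\lceil(\mu_S+\sqrt\varepsilon)\operatorname{vol}(S')\rceil$ general carriers of type $S'$, called *stacks*. Assign them cutoffs evenly distributed among the integers in $[T/8,T/4]$. The pattern of a stack may use only layers up to its cutoff.

Go through the layers in order. At layer $t$, add $t$ to the patterns of eligible stacks, one at a time. If those run out, add new general carriers with pattern $\{t\}$. Stop when $0\le\chi_t<2\omega_S$.

The number of flats placed in this layer is $(\mu_S+O(\varepsilon))\operatorname{vol}(S')$. So new carriers are needed only beyond position $T/8>\bar h$, and they affect only their own layer. Stacks never overflow their half. Hence later choices do not change earlier $\chi_t$.

Do this for every layer except layer $T$. Give that layer all the main flats left over, on new carriers.

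We must check that the leftover number $x$ is nonnegative. Both $\chi_T$ and the total Euler characteristic are affine functions of the number of carriers in layer $T$. So at the value $x$ we have, formally,
$$\chi_T=\chi-\sum_{t<T}\chi_t=o(\operatorname{vol}_B).$$
This forces $x=(\mu_S+o(1))\operatorname{vol}(S')>0$.

### Step 6. Conclusion

The discrepancy from (5.1) now has sum zero and $\ell^1$ norm $O(T\omega_S)$. Use the transfers of Step 4 in the order listed.

While the norm exceeds $10T\omega$, some discrepancy exceeds $5\omega$ and another is below $-5\omega$. A transfer of size $\omega$ between these layers lowers the norm by at least $\omega$. We need $O(T\omega_S/\omega_0)=O(T\operatorname{vol}(V')/s_{i_0})$ transfers of size $\omega_0$, and $O(T^3)$ at each later level. The installed supply suffices. The exact unit transfers at the last level achieve (5.1).

Now examine one layer $t$. The main carriers whose patterns contain $t$ contribute general flats of type $S'$, with density $\mu_S+o(1)$.

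A main carrier whose pattern omits $t$ can affect $J_t$ in only two cases. Either it is an eligible stack that was not chosen, or it is a stack whose cutoff lies within $\bar h$ of $t$. There are $O(\sqrt\varepsilon+\bar h/T)\operatorname{vol}(S')$ of these.

For this layer alone, move these carriers and the general auxiliary carriers onto grids. They remain disjoint, so the specialization is flat. Everything in $J_t$ other than the general flats of type $S'$ is now an $o(1)$-tame perturbation.

The layer is thus a system $o(1)$-close to $\nu|_{[N-1]}+\mu_S\mathbf 1_{S'}$. This vector is $c$-critical by Lemma 5, and $\chi_t\le0$. By induction the layer has no sections. The filtration and semicontinuity give $H^0=0$. ∎

## 6. From products of lines to projective space

**Proposition 11.** *Let $\nu$ be a $c$-critical density vector on $Y_{j,a}$, with $c<N$. There are $\delta>0$ and a function $d_*(\sigma)$ with the following property. Let $\sigma\ge1/\delta$ be an integer. Let $\mathcal P$ be $\delta$-close to $\nu$, with $s_i=\sigma^{10^i}$ for $i\le j$, and with $\chi(\mathcal P)\le0$. If $a\ge1$, assume $d\ge d_*(\sigma)$. If $a=1$, assume also that $\mathcal P$ has a stock. Then $H^0(\mathcal P)=0$.*

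*Proof.* Induct on $a$. The case $a=0$ is Proposition 10.

Let $\delta'$ work on $Y_{j+1,a-1}$. Choose $\varepsilon\ll\delta'$, and then $\delta\ll\varepsilon$. Given $\sigma$, put $T=\sigma^{10^{j+1}}$. Choose $d_1$ large in terms of all these quantities, and set
$$p=\Big\lceil\varepsilon\,\frac{d_1^a}{a!}\prod_{i\le j}s_i\Big\rceil.$$
Finally, let $d$ be large in terms of $d_1$.

Let $S_0$ be the type from Section 4. Remove flats of type $S_0$ for as long as $\chi$ stays nonpositive. The densities change by $O(\delta)$. Afterwards $|\chi|=O(\operatorname{vol}/\operatorname{vol}(S_0))$, which is $O(\delta)$ times the volume of a slab of thickness $T$.

We cut off slabs of thickness $T$ until the degree $x$ of the remainder lies in $[d_1,d_1+T)$. Using Lemma 9, we give the first slab Euler characteristic $\chi(\mathcal P)$, and each later slab Euler characteristic $0$. Every remainder then has $\chi=0$. Along the way we set aside $p$ general points, which stay in all later remainders and meet no later slab. The cuts are specified as follows.

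*Flats.* For each type $S\ne S_0$, keep $\lfloor n_S(x/d)^{|S\setminus[j]|}\rfloor$ of the original flats at degree $x$. In the plain cut, make $\lfloor\nu_{S_0}\operatorname{vol}_{\mathcal S}(S_0)\rfloor$ flats of type $S_0$ horizontal. Lemma 9 then adjusts this number.

*Collecting the points when $a=1$.* Use Lemma 9(c) for the first $p$ cuts. The stock is large enough, and $T$ is large enough compared with $\prod_{i<N}s_i$.

*Collecting the points when $a\ge2$.* Retain the ideal $R$ produced by one cut. At each following cut, make horizontal one of the divisors in Lemma 9(a). After $O(d^{2/3})$ cuts, $R$ has become a general point. Set it aside and repeat with a new $R$.

In either case, all $p$ points have been collected while $x\ge d/2$.

*Other perturbations.* Any $R$ that is not retained is removed at the next cut, by making its divisor $B$ horizontal. Once the points have been collected, make $\lceil2\delta T\rceil$ of the $H$-divisors of the original $F$ horizontal at each cut, as long as any remain.

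At any time, the perturbation consists of part of the original $F$ and at most two ideals $R$. So all remainders and slabs are $O(\delta)$-tame.

*The densities stay near $\nu$.* Ignoring the points set aside, the densities of the remainder are
$$\nu-\kappa\mathbf 1_{S_0}+O(\delta)$$
for some real $\kappa$. Those points have density at most $2\varepsilon$, and $\chi=0$. So Lemma 6 gives $Z(\nu-\kappa\mathbf 1_{S_0})=O(\varepsilon)$.

By Lemma 5, this function of $\kappa$ vanishes at $0$ with positive derivative. Hence $\kappa=O(\varepsilon)$ as long as $\kappa$ lies in a fixed small neighbourhood of $0$. One cut changes $\kappa$ by $O(T/d_1)$, so it never leaves that neighbourhood.

Thus Lemma 9 applies at every step, with $O(\varepsilon)$ in place of its $\delta$. Every slab is $\delta'$-close to $\nu$, and has a stock if $a=2$. By induction, no slab has sections.

*The last remainder.* Without the $p$ points, it has Euler characteristic $p$. So $Z(\nu-\kappa\mathbf 1_{S_0})=\varepsilon+O(\delta)$, and $\kappa$ lies between two positive constant multiples of $\varepsilon$. These density vectors lie in a compact subset of $\Omega$ independent of $\delta$.

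Proposition 7 gives $h^0=p$. The $p$ general points kill all these sections. Now apply (3.1) to all the cuts. ∎

## 7. Proofs of the main results

The number $a_m(d)$ is the Euler characteristic of the restriction of $\mathcal I_X(d)$ to a general $\mathbb P^m$. If (1.1) holds, then the number $n_c$ of subspaces of codimension $c$ is $O((d+1)^c)$. This follows by induction on $c$, because $a_c(d)+n_c$ involves only the smaller codimensions.

**Claim.** *Consider a sequence of pairs $(X,d)$ with $d\to\infty$, whose densities converge to a vector $\nu$ with all $Z_W(\nu)\ge0$. For all late enough terms:*

1. *$a_m(d)>0$ for $m<N$;*
2. *$H^i(\mathcal I_X(d))=0$ for $i\ge2$;*
3. *$h^0(\mathcal I_X(d))=\max(a_N(d),0)$ and $h^1(\mathcal I_X(d))=\max(-a_N(d),0)$.*

*Proof.* If $Z(\nu)>0$, then $\nu\in\Omega$, and Lemma 6 and Proposition 7 apply. Otherwise $\nu\neq0$, so $\nu$ is $c$-critical for some $c$. Part 1 then follows from Lemmas 5 and 6.

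For part 2, add the subspaces one at a time, using
$$0\to\mathcal I_{X'\cup L}(d)\to\mathcal I_{X'}(d)\to\mathcal I_{X'\cap L,\,L}(d)\to0.$$
The densities on $L$ approach a compact subset of $\Omega$, by Lemma 5. So the last term has no higher cohomology.

If $a_N(d)\le0$, then $H^0=0$ by Proposition 11 with $j=0$, or by (3.2) if $c=N$. If $a_N(d)>0$, add $a_N(d)=o(d^N)$ general points. The same results show that no sections remain, so $h^0\le a_N(d)$. Part 2 gives $h^0-h^1=a_N(d)$, and part 3 follows. ∎

**Proof of Theorem 1.** Suppose there are counterexamples with $d\to\infty$.

If they satisfy (1.1), their densities are bounded. A subsequence then contradicts the Claim.

If they fail (1.1), replace each $X$ by a minimal subarrangement that fails (1.1). We still have $(I_X)_d\ne0$. Removing one subspace restores (1.1) and changes the densities by $o(1)$, so the Claim again applies to a subsequence. Part 1 forces $a_N(d)<0$, and part 3 gives $(I_X)_d=0$. This is a contradiction. ∎

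**Proof of Theorem 2.** Let $\rho'$ be the least $d\ge0$ satisfying (1.1). By the bound on the $n_c$, we have $\rho'\to\infty$ as $n\to\infty$. Along any sequence with $n\to\infty$, pass to a subsequence whose densities in degree $\rho'$ converge. The Claim applies in all degrees within a bounded distance of $\rho'$.

In degree $\rho'$ it gives $H^1=0$. In degree $\rho'+1-i$ it gives $H^i=0$ for $i\ge2$. So $\mathcal I_X$ is $(\rho'+1)$-regular.

In degree $\rho'-1$, condition (1.1) fails, so part 1 forces $a_N(\rho'-1)<0$. Hence $H^0=0$ and $H^1\ne0$ in that degree.

Therefore $\operatorname{reg}I_X=\rho'+1$. Also $(I_X)_d=0$ for $d<\rho'$, while $\dim(I_X)_d=a_N(d)\ge0$ for $d\ge\rho'$. In particular $\rho'=\rho$. ∎

**Proof of Corollary 3.** Disjointness means $c_i+c_l>N$ for $i\ne l$. So for $m\le N$,
$$\frac{a_m(d)}{\binom{d+m}{d}}=1-\sum_{i:\,c_i\le m}\frac{\binom{d+m-c_i}{d}}{\binom{d+m}{d}}.$$
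This is nonincreasing in $m$. Hence $a_N(d)>0$ implies (1.1). Theorem 1 and the proof of Theorem 2 now give $\dim(I_X)_d=\max(a_N(d),0)$, which is maximal rank. ∎

**Proof of Corollary 4.** Put
$$\psi(x)=\sum_{0\le i\le N/c}\frac{(-x)^i}{i!\,(N-ci)!}.$$
When $n/d^c$ is bounded, $a_N(d)=d^N(\psi(n/d^c)+O(1/d))$. Since $a_N(\rho-1)<0\le a_N(\rho)$, we obtain $\psi(n/\rho^c)=O(1/\rho)$.

Every limit $x_0$ of $n/\rho^c$ corresponds to a $c$-critical density vector. By Lemma 5, $\psi$ is nonincreasing on $[0,x_0]$ and $\psi'(x_0)<0$. So $x_0$ is the least positive zero of $\psi$, namely $\xi^{-c}$, and this zero is simple. Thus $n/\rho^c=\xi^{-c}+O(1/\rho)$, which gives $\rho=\xi n^{1/c}+O(1)$.

For $c=2$, the polynomial in the statement is $H_N(x/2)/N!$. ∎
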